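\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Proof}{\noindent{\em Proof.}\ }
\newcommand{\QED}{\hfill$\square$\medskip}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\hO}{\widehat{\mathcal O}}
\newcommand{\fm}{\mathfrak m}
\newcommand{\cB}{\mathcal B}
\newcommand{\cU}{\mathcal U}
\newcommand{\cE}{\mathcal E}
\newcommand{\st}{\mathsf t}
\newcommand{\ve}{\varepsilon}

\begin{document}

\begin{center}
{\LARGE Convergent quantization of quadratic Poisson\\
\medskip brackets in any number of variables}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
Donin and Makar-Limanov showed that a quadratic Poisson bracket in three variables is quantized by quadratic relations depending linearly on $\hbar$. In any number of variables, the formality theorem supplies canonical quadratic relations, but their coefficients are only formal power series. Kontsevich conjectured in 2001 that these series converge. This has been verified, up to isomorphism, for special families of brackets.

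We prove the conjecture up to isomorphism for all quadratic brackets in any number of variables: after a linear change of generators, the series converge near the zero bracket. This holds both for Kontsevich's formula and for Tamarkin's construction with the Knizhnik--Zamolodchikov associator. The proof rests on an exponential bound for an explicit $A_\infty$-structure on polyvector fields. For invariants of the relations, and for the Sklyanin and Feigin--Odesskii brackets, no change of generators is needed. Whether it can always be omitted remains open.
\end{abstract}

\section{Convergent deformations of quadratic algebras}

We work over $\C$. Let $V$ have basis $x_1,\dots,x_n$, let $S=\C[x_1,\dots,x_n]$, and let $G=S\otimes\Lambda[\theta_1,\dots,\theta_n]$ be the Gerstenhaber algebra of polyvector fields, with $\theta_i=\partial/\partial x_i$. The generators $x_i,\theta_i$ have {\em degrees} $0,1$ and {\em weights} $1,-1$. Let $\cB$ be the space of quadratic bivectors, $X\subset\cB$ the subscheme $[b,b]=0$, and $\widehat X$ its completion at $0$. We write $d_b=[b,\cdot\,]$.

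Let $\cO$ be a quotient of a ring of convergent power series, with maximal ideal $\fm$ and completion $\hO$. A quadratic algebra over either ring is given by a free module $W$ of finite rank and a direct summand $I\subset W\otimes W$. Every graded deformation of $S$ over $\hO$ is the algebra $R_c$ with relations
$$[x_i,x_j]=\sum_{k,l}c_{ij}^{kl}\,x_k\circ x_l,\qquad f\circ g=\tfrac12(fg+gf),$$
for a unique $c\in\cB\otimes\fm\hO$. A change of generators $h\in GL(V)(\hO)$ replaces $c$ by $h\cdot c$.

We call a quadratic algebra over $\hO$ {\em convergent} if it is isomorphic to the completion of one over $\cO$. For $R_c$ this means that $h\cdot c$ has coefficients in $\cO$ for some $h\equiv1 \pmod\fm$.

The main theorem of \cite{DM} says that $R_{\hbar b}$ is a deformation of $S$ when $n=3$ and $b\in X$. For $n=4$, Sklyanin's algebras already require terms of higher order. Kontsevich's formality morphism $\cU$ \cite{K1} provides these terms for all $n$. The star product attached to $b$ is $R_{q(b)}$, where
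$$q:\widehat X\to\cB,\qquad q(b)=b+O(b^2),$$
is a $GL(V)$-equivariant formal map. Conjecture 1 of \cite{K2} asserts that $q$ converges, for this construction or for Tamarkin's.

The closest earlier result is that of Matviichuk, Pym and Schedler \cite{MPS}. Building on the toric case, due to Kontsevich, Lindberg and Pym, they prove convergence up to isomorphism for brackets that admit a filtered log symplectic toric degeneration.

We shall use Artin's theorem \cite{Ar}: if a system of analytic equations over $\cO$ has a solution in $\hO$, then it has a solution in $\cO$ congruent to it modulo $\fm$. This immediately gives {\em some} convergent quantization of each bracket. It does not show that the canonical one is convergent.

\begin{lemma}\label{retract}
The image of an idempotent graded endomorphism of a convergent quadratic algebra is convergent.
\end{lemma}
\Proof Let the algebra be the completion of $(W,I)$, and let the endomorphism be $p$. The equations $p^2=p$ and $(p\otimes p)I\subset I$ have a solution $p'\equiv p$ over $\cO$. Then $p'$ maps $(p\widehat W,(p\otimes p)\widehat I)$ to $(p'\widehat W,(p'\otimes p')\widehat I)$. On generators and on relations this map is an isomorphism modulo $\fm$, so it is an isomorphism. \QED

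Write $C(A)$ for the Hochschild cochain complex of $A$, which is a dg algebra under the cup product. We need three published results about formality morphisms.

\medskip
\noindent{\bf (F1)} \cite[Theorems 1.4 and 1.7]{RW}. There are Drinfeld associators $\Phi^t$, $0\le t\le1$, such that
$$\partial_t\Phi^t=\sum_{j\ge1}(t(1-t))^{2j}\,\tau_{2j+1}\cdot\Phi^t,\qquad \tau_{2j+1}\in\mathfrak{grt}_1.$$
Here $\Phi^0$, $\Phi^{1/2}$ and $\Phi^1$ are the Knizhnik--Zamolodchikov (KZ), Alekseev--Torossian and anti-KZ associators. The element $\tau_{2j+1}$ is represented in Kontsevich's graph complex by a cocycle $\Gamma_{2j+1}$ whose graphs have $2j+2$ vertices, all at least trivalent.

\medskip
These cocycles act on $G$ by $L_\infty$-derivations. Define formality morphisms $\cU^t$ by
\begin{equation}\label{family}
\cU^{1/2}=\cU,\qquad \partial_t\,\cU^t=\sum_{j\ge1}(t(1-t))^{2j}\,\Gamma_{2j+1}\cdot\cU^t .
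\end{equation}
They are given by graph formulas that do not depend on $n$. We denote the corresponding quantization of $b$ by $A^t_b=R_{q_t(b)}$, so that $q_{1/2}=q$.

\medskip
\noindent{\bf (F2)} An associator $\Phi$ gives an equivalence between the chain operad $C_*(E_2)$ of little discs and the Gerstenhaber operad $Ger$ \cite{T2}. There is also an equivalence of $C_*(E_2)$ with the braces operad $Br$, under which the suboperad $C_*(E_1)$ gives the cup product \cite{KS}. Together they give a map $\Psi:Ger_\infty\to Br$ and a $Ger_\infty$-quasi-isomorphism $G\to C(S)$ \cite{T1,DP}. For $\Phi=\Phi^{1/2}$, its $L_\infty$ part is homotopic to $\cU$ \cite[Theorem 1]{W}. The construction is $GRT_1$-equivariant \cite{DP}. Hence for $\Phi=\Phi^t$ its $L_\infty$ part is homotopic to $\cU^t$.

\medskip
\noindent{\bf (F3)} \cite{DW}. Within its homotopy class, $\Psi$ can be chosen to commute with twisting by Maurer--Cartan elements.

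\medskip
Let $As_\infty$ be the nonsymmetric operad of cellular chains of the associahedra $K_k$. Restricting the equivalence $C_*(E_2)\simeq Ger$ to $E_1$ gives a map $m^\Phi:As_\infty\to Ger$, defined up to homotopy. It turns each dg Gerstenhaber algebra into an $A_\infty$-algebra with the same binary product.

\begin{proposition}\label{formality}
Let $b$ be a quadratic Poisson bivector with coefficients in the ideal of definition of an adically complete $\C$-algebra. The tangent map $F_1$ of $\cU^t$ at $b$ sends each linear vector field to itself. It is the first component of a weight-preserving $A_\infty$-quasi-isomorphism
$$F:(G,d_b,m^{\Phi^t})\to C(A_b^t).$$
\end{proposition}
\Proof The higher components of $\cU$ vanish when one argument is a linear vector field \cite[Section 7]{K1}. So do the $\Gamma_{2j+1}$, which differentiate every argument at least three times. This proves the first assertion.

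Now twist the $Ger_\infty$-morphism of (F2) by $b$. By (F3), its target becomes the Hochschild complex of the deformed algebra, with the structure given by $\Psi$. Restrict along a lift of $m^{\Phi^t}$ to $Ger_\infty$. On the target, the resulting $A_\infty$-structure is homotopic to the cup product. Finally, the homotopy with $\cU^t$ identifies the deformed algebra with $A^t_b$ and makes the linear term homotopic to $F_1$. Since $GL(V)$ is reductive, all morphisms and homotopies may be chosen equivariant. \QED

Our goal is to show that all the algebras $A_b^t$ are convergent (Theorem \ref{main}). In the next two sections we replace $m^{\Phi^0}$ and $m^{\Phi^1}$ by explicit structures and bound their growth.

\section{An $A_\infty$-structure on polyvector fields}

Let $T$ be a planar binary tree with $k\ge2$ leaves. Number its nodes so that node $a$ lies between leaves $a$ and $a+1$. Give each node $a$ other than the root a coordinate $s_a$, and write $\bar a$ for its parent. Put
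$$g_{\rm root}=1,\qquad g_a=s_ag_{\bar a},\qquad z_1=0,\qquad z_{i+1}=z_i+g_i .$$
Also put $r_i=g_a$, where $a\in\{i-1,i\}$ is the node carrying leaf $i$.

For $0<s_a\le1$ we obtain those configurations on a line which split according to $T$ when repeatedly cut at a largest gap. The cubes $[0,1]^{k-2}$, glued along the faces $s_a=1$, form the usual cubical subdivision of $K_k$. The faces $s_a=0$ are the images of the operadic compositions.

On a cube we allow forms that are polynomials in $\log s_a$ and $d\log s_a$, with coefficients analytic on the closed cube. To restrict to $s_a=0$, set $s_a$, $\log s_a$ and $d\log s_a$ equal to zero. To integrate, take $\int_\eta^1$ in each variable and retain the constant term as $\eta\to0$, discarding powers of $\log\eta$. Stokes' formula holds with these conventions. For analytic $f$ the regularized integral is
\begin{equation}\label{reg}
\int_0^1 f(s)\frac{ds}s:=\int_0^1\frac{f(s)-f(0)}s\,ds .
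\end{equation}

Let $\mathfrak t_k$ be the completed Drinfeld--Kohno Lie algebra, with generators $\st_{ij}$. Let $\mathfrak f_k$ be its direct sum with central generators $\sigma_1,\dots,\sigma_k$. These algebras form an operad: substituting a set $J$ for an index $i$ sends
$$\st_{ij}\mapsto\sum_{l\in J}\st_{lj},\qquad
\sigma_i\mapsto\sum_{l\in J}\sigma_l+\sum_{l<l'\in J}\st_{ll'} .$$
Consider the Chevalley--Eilenberg chains $C_*(\mathfrak t)$ and $C_*(\mathfrak f)$. The cycles lying in the exterior algebra on the generators form the operads $Ger$ and $BV$, respectively, and both inclusions are quasi-isomorphisms \cite{T2,Se}.

For $\kappa=\pm2\pi\sqrt{-1}$ consider the flat connection
$$\vartheta=\frac1\kappa\Big(\sum_{i<j}\st_{ij}\,d\log(z_j-z_i)+\sum_i\sigma_i\,d\log r_i\Big).$$
It agrees on adjacent cubes. It is also {\em operadic}, meaning that on a face $s_a=0$ it restricts to the composition of the connections of smaller arity.

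To see this, let $J$ be the set of leaves above $a$. For $i,j\in J$, the forms $d\log(z_j-z_i)$ and $d\log r_i$ restrict to the corresponding forms of the subtree, plus $d\log g_{\bar a}$. But $g_{\bar a}$ is the radius $r_J$ of the leaf $J$ in the quotient tree. So the extra terms add up to the image of $\sigma_J\,d\log r_J$. All other forms restrict to those of the quotient tree.

By Stokes' formula, an operadic family of flat connections defines a map $As_\infty\to C_*(\mathfrak f)$, namely $[K_k]\mapsto\int_{K_k}\exp\vartheta$. For our connection $[\vartheta,\vartheta]=0$, so the values lie in $BV$. We obtain a map $m:As_\infty\to BV$.

The operad $BV$ acts on $G$ through $\Delta=\sum_l\partial_{x_l}\partial_{\theta_l}$. Let $w$ run over the $2n$ variables $x_l,\theta_l$, and let $w^*$ be the conjugate variable. On $G^{\otimes k}$, put $\Pi_{ij}=\sum_w\partial_w^{(i)}\partial_{w^*}^{(j)}=\Pi_{ji}$, and let $\Delta_i$ be $\Delta$ acting on the $i$-th factor. Writing $\mu$ for multiplication, we have
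\begin{equation}\label{mk}
m_k=\mu\int_{K_k}\exp\Theta,\qquad
\Theta=\frac1\kappa\Big(\sum_{i\ne j}\frac{dz_i}{z_i-z_j}\,\Pi_{ij}+\sum_i d\log r_i\;\Delta_i\Big).
\end{equation}
We call $b$ {\em unimodular} if $\Delta b=0$. In this case $(G,d_b)$ is a dg $BV$-algebra, so $(G,d_b,m)$ is an $A_\infty$-algebra.

\begin{proposition}\label{homotopy}
The two maps $m$, for the two signs of $\kappa$, are homotopic to $m^{\Phi^0}$ and $m^{\Phi^1}$, regarded as maps to $BV$. Consequently, for unimodular $b$ and $t=0,1$, there is a weight-preserving $A_\infty$-quasi-isomorphism $F:(G,d_b,m)\to C(A^t_b)$ with linear term $F_1$.
\end{proposition}
\Proof On $K_3$ put $x=g_1/(g_1+g_2)$. Then $\kappa\vartheta$ equals
$$\st_{12}\,d\log x+\st_{23}\,d\log(1-x)$$
plus central multiples of $d\log(g_1+g_2)$ and $d\log r_i$. The logarithms in these central terms have regularized value $0$ at both ends. So the regularized holonomy is the KZ or the anti-KZ associator, according to the sign of $\kappa$. Call it $\Phi$.

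Tamarkin's equivalence is obtained by taking classifying spaces and chains in the map from parenthesized braids to $\exp\mathfrak t$ defined by $\Phi$. Model the classifying space of $\exp\mathfrak t_k$ by flat connections (compare \cite{SW}). Then the restriction to $E_1$ is the map attached to an operadic family $\vartheta'$ of flat, piecewise polynomial $\mathfrak t$-connections on the $K_k$, with holonomy $\Phi$ along $K_3$.

Every edge of $K_k$ is an operadic composition of $K_3$ with points. Hence $\vartheta$ and $\vartheta'$ have the same holonomies between vertices. Since $K_k$ is contractible, there is a unique gauge transformation $u$ from $\vartheta$ to $\vartheta'$ that equals $1$ at the vertices. Its coefficients are functions of the allowed kind, and it is operadic by uniqueness.

Apply $\exp(\lambda\log u)$ to $\vartheta$. This gives an operadic family of flat connections on $K_k\times[0,1]$, polynomial in $\lambda$ in each Lie degree. Integration over $K_k$ gives a homotopy between the two maps to $C_*(\mathfrak f)$. Since $As_\infty$ is cofibrant, they are already homotopic in $BV$.

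Such a homotopy yields an $A_\infty$-isomorphism whose components are $BV$ operations and whose linear term is the identity. These operations preserve weight. Compose with the morphism of Proposition \ref{formality}. \QED

{\bf Remark.} Alm \cite{Al} constructed an $A_\infty$-structure on $BV$-algebras from regularized integrals of logarithmic forms over associahedra. Formula (\ref{mk}) is a variant of his construction, with a different regularization. A related use of logarithmic regularization to prove formality of $E_2$ appears in \cite{DPP}.

\section{Growth of the higher products}

Let $\|\cdot\|$ be the sum of the absolute values of the coefficients of an element of $G$.

\begin{proposition}\label{bound}
For each $M$ there is a constant $C=C(n,M)$ with the following property. Let $\phi_1,\dots,\phi_k$ be monomials, and let $D_i$ be the polynomial degree of $\phi_i$ in $x$ and $\theta$ together. If
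\begin{equation}\label{balanced}
\Big|\sum_{i\le j}(D_i-2)\Big|\le M\qquad(1\le j\le k),
\end{equation}
then $\|m_k(\phi_1,\dots,\phi_k)\|\le C^k$.
\end{proposition}

There are fewer than $4^k$ trees, so we fix one tree $T$. Write the integrand on its cube as $f(s)\prod_a ds_a/s_a$. We shall estimate $f$ at certain complex points. Put
$$\ell_a=1+\sum_{a'\ \text{a child node of}\ a}u_{a'},\qquad u_a=|s_a|\,\ell_a,\qquad \ve=1/20 .$$
Thus $u_a|g_{\bar a}|$ is the total length of the gaps in the subtree at $a$. Call a node $a$ other than the root {\em small} if $u_a\le\ve$. Call $s\in\C^{k-2}$ {\em admissible} if $s_a\in[0,1]$ for every node that is not small. Put $\delta_i=|r_i|$.

\begin{lemma}\label{hilbert}
Let $s$ be admissible. If $a$ is the nearest common ancestor of leaves $i$ and $j$, then the polynomial $(z_j-z_i)/g_a$ has modulus at least $1/2$ at $s$. In particular, $f$ is holomorphic near $s$.

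If no coordinate of $s$ vanishes, then the matrix
$$H_{ij}=\frac{\sqrt{\delta_i\delta_j}}{z_i-z_j}\quad(i\ne j),\qquad H_{ii}=0,$$
has $\ell^2$ operator norm bounded by an absolute constant.
\end{lemma}
\Proof By continuity we may assume throughout that no coordinate vanishes. Cut $T$ along the edge joining each small node to its parent. Consider one piece, and rotate the plane so that its gaps are positive. Its {\em branches} $J$, ordered from left to right, are single leaves or full subtrees at small nodes. Consecutive branches are separated by one gap of the piece.

Let $\rho_J$ be the gap of the node carrying $J$, and let $\zeta_J$ be the position of the first leaf of $J$. Then $\rho_J$ is at most either adjacent gap of the piece, and the gaps inside $J$ have total length at most $\ve\rho_J$. So the points $\zeta_J$ lie on the graph of a function with Lipschitz constant at most $1$.

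Let $\Sigma$ be the sum of the gaps of the piece between two distinct branches $J$ and $J'$. For $i\in J$ and $j\in J'$ we have
$$\Sigma\ge\max(\rho_J,\rho_{J'}),\quad
|{\rm Re}(\zeta_J-\zeta_{J'})|\ge(1-\ve)\Sigma,\quad
|z_i-z_j|\ge(1-3\ve)\Sigma .$$
Every pair of leaves is separated in this way in exactly one piece. The first assertion follows.

For $\xi\in\C^k$ put $\xi_J=\rho_J^{-1/2}\sum_{i\in J}\delta_i^{1/2}|\xi_i|$. We claim that the contribution of one piece to $\sum H_{ij}\xi_i\xi'_j$ is at most
\begin{equation}\label{piece}
{\rm const}\cdot\Big(\sum_J\xi_J^2\Big)^{1/2}\Big(\sum_J{\xi'_J}^2\Big)^{1/2}.
\end{equation}

Let $I_J$ be the arc of the Lipschitz graph over the interval of length $\rho_J/2$ centred at ${\rm Re}\,\zeta_J$, with measure $d\,{\rm Re}\,z$. For $z\in I_J$ and $z'\in I_{J'}$ we have $|{\rm Re}(z-z')|\ge\Sigma/3$ and
$$\Big|\frac1{z_i-z_j}-\frac1{z-z'}\Big|\le{\rm const}\cdot\frac{\rho_J+\rho_{J'}}{|z-z'|^2}.$$
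Spread the mass $\sum_{i\in J}\delta_i^{1/2}\xi_i$ uniformly over $I_J$. The resulting step function has squared $L^2$ norm at most $2\sum\xi_J^2$. Do the same for $\xi'$.

The kernel $1/(z-z')$ is bounded on $L^2$ of a Lipschitz graph \cite{CMM}, and the terms with $J=J'$ contribute zero by antisymmetry. For the error kernel, use the corresponding step functions built from $|\xi|$ and $|\xi'|$. Integration against $\rho_J|z-z'|^{-2}$ over $|{\rm Re}(z-z')|\ge\rho_J/3$ is dominated by the Hardy--Littlewood maximal function, and the term with $\rho_{J'}$ is symmetric. This proves (\ref{piece}).

It remains to sum over the pieces. If $J$ is a leaf $i$, then $\xi_J=|\xi_i|$. Otherwise $J$ starts another piece, whose branches $J'$ satisfy $\sum\rho_{J'}\le2\ve\rho_J$. By Cauchy--Schwarz, $\xi_J^2\le2\ve\sum\xi_{J'}^2$. Hence the sum of $\xi_J^2$ over all branches of all pieces is at most $(1-2\ve)^{-1}\sum|\xi_i|^2$. Summing (\ref{piece}) and applying Cauchy--Schwarz once more finishes the proof. \QED

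\begin{lemma}\label{pointwise}
Assume (\ref{balanced}) and put $e=2M+12$. At every admissible point with nonzero coordinates,
$$\|f(s)\|\le C^k\prod_a|s_a|^{-e},\qquad C=C(n,M).$$
\end{lemma}
\Proof Put $P_i^w=dz_i\,\partial^{(i)}_w$ and $Q_j^w=\partial^{(j)}_{w^*}$. Then
$$\exp\Theta=\prod_i\big(1+\kappa^{-1}d\log r_i\,\Delta_i\big)\;
\prod_w\exp\Big(\frac1\kappa\sum_{i,j}H_{ij}\,\frac{P^w_i}{\sqrt{\delta_i}}\,\frac{Q^w_j}{\sqrt{\delta_j}}\Big).$$
For fixed $w$, the symbols $P_i^w$ and $Q_j^w$ are either all even or all odd. Expand the corresponding exponential in monomials in $P_i^w/\sqrt{\delta_i}$ and $Q_j^w/\sqrt{\delta_j}$. A coefficient of bidegree $(p,p)$ is a matrix entry of $S^p(H/\kappa)$ or $\Lambda^p(H/\kappa)$ in an orthonormal basis, divided by a number at least $1$. So its modulus is at most $\|H/\kappa\|^p$.

Consider one term of the full expansion. Suppose it contains $\alpha_i$ symbols $P_i$, $\beta_i$ symbols $Q_i$, and $\gamma_i$ copies of $\Delta_i$. It contributes only if $\alpha_i,\gamma_i\le1$ and $\beta_i\le D_i\le2M+2$. Thus at most $C^k$ terms contribute, and differentiating the $\phi_i$ costs another factor $C^k$. The differential form in the term is
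$$\Omega=\bigwedge_{\alpha_i=1}dz_i\wedge\bigwedge_{\gamma_i=1}d\log r_i,\qquad \sum_i(\alpha_i+\gamma_i)=k-2 .$$
Let $|\Omega|$ be the modulus of its coefficient with respect to $\prod d\log s_a$. By Lemma \ref{hilbert}, it suffices to bound
\begin{equation}\label{twofactors}
|\Omega|\prod_i\delta_i^{-(\alpha_i+\beta_i)/2}
=\Big(|\Omega|\prod_i\delta_i^{-\alpha_i}\Big)\prod_i\delta_i^{(\alpha_i-\beta_i)/2}.
\end{equation}

Put $\mathcal T=\sum_{a=1}^{k-2}\big|\log|g_a/g_{a+1}|\big|$. The nodes of a subtree form an interval, so each edge lies on at most two of the paths joining consecutive nodes. Therefore
$$\sum_i|\log(\delta_i/\delta_{i+1})|\le\mathcal T\le2\sum_a\log|s_a|^{-1}.$$

For the first factor of (\ref{twofactors}), let $i_1<i_2<\cdots$ be the indices with $\alpha_i=1$, and put $i_0=1$. In $\Omega$, replace $dz_{i_l}$ by
$$dz_{i_l}-dz_{i_{l-1}}=\sum_{i_{l-1}\le a<i_l}g_a\,d\log g_a .$$
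The bases $d\log g_a$ and $d\log s_a$ differ by a matrix of determinant $\pm1$. Bounding a determinant by the product of the $\ell^1$ norms of its rows, we get
$$|\Omega|\prod_i\delta_i^{-\alpha_i}\le\prod_l\ \sum_{i_{l-1}\le a<i_l}\frac{|g_a|}{\delta_{i_l}}\le2^k\exp\mathcal T .$$

For the second factor, put $N_j=\sum_{i\le j}(\alpha_i-\beta_i)$, so that $N_k=0$. Let $U_i=D_i-\alpha_i-\beta_i-2\gamma_i\ge0$ be the degree left in $\phi_i$. Then
$$\alpha_i-\beta_i=2(\alpha_i+\gamma_i-1)-(D_i-2)+U_i,$$
$$\sum_iU_i=\sum_iD_i-2(k-2)\le M+4 .$$
The factors of $\Omega$ with $i\le j$ lie in the span of $dg_1,\dots,dg_j$. Those with $i>j$ lie in the span of $dz_{j+1},dg_j,\dots,dg_{k-1}$. So $\Omega\ne0$ implies
$$j-3\le\sum_{i\le j}(\alpha_i+\gamma_i)\le j .$$
Together with (\ref{balanced}), this gives $|N_j|\le2M+10$. The second factor equals $\prod_j(\delta_j/\delta_{j+1})^{N_j/2}$, so it is at most $\exp((M+5)\mathcal T)$.

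Thus (\ref{twofactors}) is at most $2^k\exp((M+6)\mathcal T)\le2^k\prod|s_a|^{-e}$. \QED

\noindent{\em Proof of Proposition \ref{bound}.} Let $0<R<1$, and let $F$ be holomorphic near $[0,1]\cup\{|s|\le R\}$. Formula (\ref{reg}) and the Schwarz lemma give
\begin{equation}\label{cauchy}
\Big\|\int_0^1F\,\frac{ds}s\Big\|\le\int_R^1\|F\|\,\frac{ds}s+\Big(2+\log\frac1R\Big)\max_{|s|=R}\|F\| .
\end{equation}

Integrate the variables one at a time, moving away from the root. Let $L$ consist of the root and the nodes already integrated. Let $\partial L$ be the set of nodes outside $L$ whose parents are in $L$, and let $f_L$ be the resulting function of the remaining variables. We claim that, at admissible nonzero values of these variables,
$$\|f_L\|\le C^kC_1^{|L|}\prod_{a\notin L}|s_a|^{-e}\prod_{a\in\partial L}(1+u_a)^{e+1},$$
where $C_1\ge1$ depends only on $e$. When $L$ is the root alone, this follows from Lemma \ref{pointwise}.

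Take $a\in\partial L$ and put $R=\ve/\ell_a$. The number $\ell_a$ depends only on variables strictly above $a$. Every value of $s_a$ in $[0,1]\cup\{|s_a|\le R\}$ is admissible, whatever real values in $[0,1]$ the integrated variables take. Hence $f_L$ is holomorphic in $s_a$ there, and (\ref{cauchy}) applies. It replaces the factor $|s_a|^{-e}(1+u_a)^{e+1}$ by
$$\int_R^1s^{-e}(1+s\ell_a)^{e+1}\frac{ds}s+\Big(2+\log\frac1R\Big)R^{-e}(1+\ve)^{e+1}\le C_1\ell_a^{e+1}.$$
For the integral we used $1+s\ell_a\le(1+\ve^{-1})s\ell_a$ when $s\ge R$.

Finally, $\ell_a\le\prod(1+u_{a'})$, the product being over the child nodes of $a$. This proves the claim for $L\cup\{a\}$. When $L$ contains all the nodes, the claim is the required bound. \QED

{\bf Remark.} For real points, Lemma \ref{hilbert} is the weighted Hilbert inequality of Montgomery and Vaughan \cite{MV}. Bounding a sum over all contractions by an operator norm, as in Lemma \ref{pointwise}, is a standard device of constructive field theory.

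\section{Quantization of quadratic Poisson brackets in arbitrary dimension}

\begin{theorem}\label{main}
For every $n$ and every $t\in[0,1]$ there is a formal map $h:\widehat X\to GL(V)$, with $h(0)=1$, such that $h\cdot q_t$ converges on a neighbourhood of $0$ in $X$. In particular, this holds for Kontsevich's quantization ($t=1/2$) and for Tamarkin's quantization with the KZ associator ($t=0$).
\end{theorem}
\Proof In the first two cases, $b$ is a Poisson bivector with coefficients in the maximal ideal of any algebra $\cO$ as in Section 1. We show that $A=A^t_b$ is convergent. The theorem concerns the local ring of $X$ at $0$ and the tautological bivector.

\medskip
\underline{Unimodular case, $t=0$ or $1$.}

\medskip
Let $N=\Lambda V$, with $\Lambda^jV$ placed in degree $-j$ and weight $j$. Extend $d_b$ and $m$ to $\cE=G\otimes{\rm End}\,N$ using the matrix product. Each weight component of $\cE$ is finite-dimensional. Let $\iota_i$ be contraction with the $i$-th dual basis vector, and put $\omega_0=\sum x_i\otimes\iota_i$. Modulo $\fm$, this is a Maurer--Cartan element of weight $0$.

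For $\omega=\omega_0+\omega'$ of degree $1$ and weight $0$, consider the Maurer--Cartan expression
$$d_b\omega+\sum_{k\ge2}\pm m_k(\omega,\dots,\omega),$$
and the twisted operations $m_1^\omega$ and $m_2^\omega$ on fixed weight components. We claim that these are convergent power series in $\omega'$.

Take a basis element of $\cE$ of weight $w$ and degree $p$. It is a monomial of polynomial degree $D$ tensored with a matrix unit $\Lambda^jV\to\Lambda^{j'}V$. Since $D$ is the weight of the monomial plus twice its degree,
$$D-2=j'-j+(w+2p-2).$$
For the entries of $\omega$ the last term vanishes. So in a nonzero product of matrix units the sums in (\ref{balanced}) telescope, and (\ref{balanced}) holds with $M$ independent of $k$. The one or two additional arguments change $M$ by a bounded amount. Hence the terms of arity $k$ have norm at most $C^k$.

Moreover, a product of $n+1$ consecutive operators $\iota_i$ is zero. Thus a nonzero term containing $\omega'$ exactly $l$ times has $k\le(n+1)(l+3)$. The part of degree $l$ in $\omega'$ is therefore bounded by $C_2^{l+1}\|\omega'\|^l$. This proves the claim.

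Suppose next that $\omega\equiv\omega_0$ solves the Maurer--Cartan equation over $\hO$. The morphism $F$ of Proposition \ref{homotopy} sends it to a Maurer--Cartan element $F_*\omega$ of $C(A)\otimes{\rm End}\,N$. For reasons of degree, $F_*\omega\equiv\omega_0$. The twisted morphism is a quasi-isomorphism, as one sees by reducing modulo $\fm$ and using the finite filtration coming from $N$.

Put $B=A\otimes A^{\rm op}$. The cap product is a quasi-isomorphism of dg algebras from $C(A)$ to the endomorphisms of the bar resolution ${\rm Bar}(A)$ of the $B$-module $A$. So $F_*\omega$ twists the differential of ${\rm Bar}(A)\otimes N$, giving a bounded above complex of free graded $B$-modules.

Modulo $\fm$, this complex is quasi-isomorphic to the Koszul complex $S\otimes\Lambda V$. Its components of fixed degree and weight have finite rank over $\hO$. By Nakayama's lemma, it is a resolution of the augmentation module $\hO$. We obtain an isomorphism of algebras
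\begin{equation}\label{ext}
H(\cE\otimes\hO,m_1^\omega)\cong{\rm Ext}_B(\hO,\hO).
\end{equation}

The same argument applies to $b=0$ and $\omega=\omega_0$. It shows that the cohomology of $(\cE,m_1^{\omega_0})$ is $\Lambda(V^*\oplus V^*)$, with $\Lambda^j$ in degree $j$ and weight $-j$. In particular, $H^2$ vanishes in weight $0$. So $\omega_0$ lifts, order by order, to a Maurer--Cartan element over $\hO$. The equation is analytic, so Artin's theorem gives a solution $\omega\equiv\omega_0$ over $\cO$.

For this $\omega$, the operations $m_1^\omega$ and $m_2^\omega$ are defined over $\cO$. The component of weight $-j$ is a finite complex of free $\cO$-modules, whose cohomology modulo $\fm$ lies only in degree $j$. It therefore splits as a contractible complex plus a free module $H^j$. We obtain a product $H^1\otimes H^1\to H^2$ over $\cO$.

By (\ref{ext}), the completion of this product is dual to the inclusion of the quadratic relations of $B$ in $B_1\otimes B_1$. Hence $B$ is convergent. The augmentation of $A^{\rm op}$ defines an idempotent endomorphism of $B$ with image $A$. By Lemma \ref{retract}, $A$ is convergent.

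\medskip
\underline{General case, $t=0$ or $1$.}

\medskip
The linear vector field $Z=\Delta b$ satisfies $\Delta Z=0$ and $[Z,b]=0$. Add a variable $y$, and put
$$\eta=y\,\partial/\partial y,\qquad b_\lambda=b-\lambda\,\eta Z .$$
Each $b_\lambda$ is a quadratic Poisson bivector in $n+1$ variables. Since $\Delta(\eta Z)=Z$, the bivector $b_1$ is unimodular.

The star product $\mu_\lambda$ of $b_\lambda$ preserves the degree in $y$. Let $A(\lambda)$ be its subalgebra of $y$-degree zero. Then $A(0)=A$. By the first case and Lemma \ref{retract}, $A(1)$ is convergent.

Apply Proposition \ref{formality} with $\lambda$ as a polynomial parameter. Both $\eta$ and $Z$ are $d_{b_\lambda}$-closed, so
$$\partial_\lambda\mu_\lambda=-F_1(\eta Z)=\pm\,\eta\cup Z\pm d_{\rm Hoch}F_2(\eta,Z).$$
The cochain $F_2(\eta,Z)$ vanishes modulo $\fm$. We may replace it by its component preserving the $y$-degree. On $A(\lambda)$ the term $\eta\cup Z$ vanishes. So the derivative of the product on $A(\lambda)$ is the coboundary of a weight-preserving cochain with coefficients in $\fm\hO$. Integrating this cochain gives a graded isomorphism $A(0)\cong A(1)$. Thus $A$ is convergent.

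\medskip
\underline{Arbitrary $t$.}

\medskip
Let $\mathfrak n=\prod_{k\ge1}\mathfrak n_k$, where $\mathfrak n_k$ consists of the vector fields on $\cB$ with homogeneous coefficients of degree $k+1$. Then $\exp\mathfrak n$ is the group of formal automorphisms tangent to the identity. For $v=\sum v_k\in\mathfrak n$, define $\varphi^v_t$ by
\begin{equation}\label{flow}
\partial_t\varphi^v_t=\sum_k(t(1-t))^{k-1}\,v_k\circ\varphi^v_t,\qquad\varphi^v_0={\rm id}.
\end{equation}
The component of degree $k$ of $\log\varphi_1^v$ is a nonzero multiple of $v_k$ plus a universal Lie polynomial in the $v_j$ with $j<k$. So $v\mapsto\varphi_1^v$ is a bijection from $\mathfrak n$ to $\exp\mathfrak n$. The same holds for every closed graded subalgebra of $\mathfrak n$ and for its graded quotients.

Let $\mathfrak e\subset\mathfrak n$ consist of the $GL(V)$-equivariant fields tangent to $X$. Let $\mathfrak g\subset\mathfrak n$ consist of the fields whose restriction to $\widehat X$ has the form $\xi(b)\cdot b$, where $\xi$ takes values in $\mathfrak{gl}(V)$ and $\xi(0)=0$. Then $\mathfrak g$ is a closed graded ideal in $\mathfrak a=\mathfrak e+\mathfrak g$. The group $\exp\mathfrak g$ consists of the elements of $\exp\mathfrak n$ whose restriction to $\widehat X$ has the form $h(b)\cdot b$ with $h(0)=1$.

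The cocycle $\Gamma_{2j+1}$ induces a vector field in $\mathfrak e\cap\mathfrak n_{2j+1}$. So (\ref{family}) gives $v\in\mathfrak e$ such that
$$q_t\circ\varphi_t^v=q_0\qquad\text{on }\widehat X .$$
By equivariance, $h(b)\cdot q_t(b)=q_t(h(b)\cdot b)$. Hence the previous case provides $\psi_0,\psi_1\in\exp\mathfrak g$ and convergent $Q_0,Q_1\in\exp\mathfrak n$ such that $Q_i=q_i\circ\psi_i$ on $\widehat X$.

The convergent map $Q_1^{-1}Q_0$ agrees on $\widehat X$ with $\psi_1^{-1}\varphi_1^v\psi_0$. It therefore belongs to $\varphi_1^v\exp\mathfrak g\subset\exp\mathfrak a$. Write it as $\varphi_1^{v'}$ with $v'\in\mathfrak a$. Uniqueness in $\mathfrak a/\mathfrak g$ gives $v'\equiv v$ modulo $\mathfrak g$. Consequently
$$\psi=\varphi_t^v\,\psi_0\,(\varphi_t^{v'})^{-1}\in\exp\mathfrak g .$$
By Lemma \ref{twistor} of the Appendix, $\varphi_t^{v'}$ converges. So $q_t\circ\psi=Q_0\circ(\varphi_t^{v'})^{-1}$ converges on $X$ near $0$, and it has the required form $h\cdot q_t$. \QED

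\begin{corollary}
Let $q$ be Kontsevich's series, in any number $n$ of variables.

{\bf a)} There is $\rho_n>0$ such that, for every $b\in X$, the canonical quantization of $\hbar b$ has a presentation
$$[x_i,x_j]=\sum_{k,l} c_{ij}^{kl}(\hbar)\,x_k\circ x_l,\qquad c(\hbar)=\hbar b+O(\hbar^2),$$
with $c$ holomorphic for $|\hbar|\,\|b\|<\rho_n$.

{\bf b)} For every $GL(V)$-invariant polynomial $P$ on $\cB$, the series $P\circ q$ converges on $X$ near $0$.

{\bf c)} If $b\in X$ is preserved by a finite group $\Gamma\subset GL(V)$ acting irreducibly on $V$, then the series $q(\hbar b)$ itself converges for small $\hbar$.
\end{corollary}
\Proof For a), take $c(\hbar)=(h\cdot q)(\hbar b)$. For b), note that $P\circ q=P\circ(h\cdot q)$.

For c), start with $c$ as in a). The equations saying that $h'\cdot c$ is $\Gamma$-invariant have a formal solution $h'\equiv1$, because $q(\hbar b)$ is invariant. By Artin's theorem they have a convergent one. So we may assume that $c$ is invariant.

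The elements $h\equiv1$ with $h\cdot q(\hbar b)=c$ form a torsor under a pro-unipotent group. The finite group $\Gamma$ acts compatibly by conjugation, so it has a fixed point. By Schur's lemma this fixed point is a scalar. Scalars act trivially on $\cB$, so $q(\hbar b)=c$. \QED

Part c) applies to the Sklyanin and Feigin--Odesskii brackets, which are invariant under a finite Heisenberg group.

\medskip
{\bf Remark.} Theorem \ref{main} establishes Kontsevich's conjecture in the same sense as \cite{MPS}, that is, up to isomorphism of algebras. For Tamarkin's construction, which is defined only up to homotopy, this is the natural form of the statement. For Kontsevich's formula one can also ask whether $h=1$ always works. We do not prove this, since our argument gives no control over the growth of $h$.

\section{APPENDIX: convergence of the interpolating flow}

We keep the notation $\mathfrak n$ and $\varphi_t^v$ of (\ref{flow}). Here $\cB$ may be any finite-dimensional vector space.

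\begin{lemma}\label{twistor}
If $\varphi_1^v$ converges, then so do $v$ and all the $\varphi_t^v$.
\end{lemma}
\Proof Put $g=\varphi_1^v$ and $v(z)=\sum_k z^{k-1}v_k$. For $f\in\exp\mathfrak n$, write $f_{(\rho)}(y)=\rho^{-1}f(\rho y)$. This operation is induced by multiplication by $\rho^k$ on $\mathfrak n_k$. On the plane with coordinates $(\xi,\eta)$, consider the $\mathfrak n$-valued connection
$$v(\xi\eta)\,(\eta\,d\xi-\xi\,d\eta).$$
By (\ref{flow}), its parallel transport along the line from $(0,\beta)$ to $(\alpha,0)$ is $g_{(\alpha\beta)}$.

The points $(0,1+\lambda^{-1})$, $(1,1)$ and $(1+\lambda,0)$ are collinear. Splitting the transport at $(1,1)$ gives
$$g_{(\rho)}=g_+(\lambda)\circ g_-(\lambda),\qquad\rho=(1+\lambda)^2/\lambda,$$
where the Taylor coefficients of $g_\pm$ are polynomials in $\lambda^{\pm1}$. Define $c(z)$ and $e(z)$ by
$$\dot c=v(z)\circ c,\qquad\dot e=-v(z)\circ e,\qquad c(0)=e(0)={\rm id}.$$
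These are the transports along $\eta=1$ and $\xi=1$. Therefore $g_-(\infty)=c(1)$ and $g_+(0)=e(1)^{-1}$.

Write $g_-(\lambda)^{-1}c(1)(y)=y+f(y,\lambda)$. Then $f$ contains only negative powers of $\lambda$. On the other hand,
$$g_{(\rho)}(y+f)=g_+(\lambda)c(1)(y)$$
contains no negative powers, and its constant term in $\lambda$ is $w(y)$, where $w=e(1)^{-1}c(1)$.

Let $P_-$ be the projection onto negative powers in the Banach algebra of absolutely convergent Laurent series on $|\lambda|=1$. Since $g$ converges, the equation
$$P_-\,g_{(\rho)}(y+f)=0$$
is analytic near $(y,f)=(0,0)$. Its derivative in $f$ there is the identity. So it has a unique formal solution, and this solution converges by the implicit function theorem. Hence $w$ converges.

By homogeneity, $w(z):=e(z)^{-1}c(z)$ equals $w_{(z)}$. It is therefore analytic for $|z|\le2$ and small $y$. In group notation,
$$w(z)^{-1}\dot w(z)=2\,c^{-1}v(z)\,c=2\,c^{-1}\dot c .$$
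Thus $c(z)^{-1}$ is the flow of the analytic time-dependent vector field $-\frac12w(z)^{-1}\dot w(z)$, which vanishes at $y=0$. It follows that $c(z)$ is analytic for $|z|\le1$ and small $y$. Hence $v=\dot c\,c^{-1}|_{z=1}$ converges. Equation (\ref{flow}) now has an analytic right-hand side, so $\varphi_t^v$ converges too. \QED

{\bf Remark.} The connection used here, and the factorization of its holonomy along lines, come from Kapranov's twistor description of mixed Hodge structures \cite{Ka}. We have applied that construction to germs of analytic automorphisms.

\end{document}
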